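\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\sM}{\mathsf M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Limiting field and wave-action spectrum of noise-induced modulational instability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A plane wave of the focusing nonlinear Schr\"odinger equation, seeded with weak noise, breaks up into a stationary state known as integrable turbulence. In the limit of long times and large periods, we identify this state with an ergodic field driven by one three-dimensional Brownian motion and obtain a formula for its correlation function. The wave-action spectrum has no atom, diverges at $k=0$ at least like $|k|^{-1/2}$ in an averaged sense, and has a stretched exponential tail with exponent $2/3$.
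\end{abstract}

\section{Introduction}

We consider the focusing nonlinear Schr\"odinger equation on a circle of length $\ell$, started from a randomly perturbed plane wave:
\begin{equation}\label{nls}
i\partial_tu+\partial_x^2u+2|u|^2u=0,\qquad u(0,x)=u_0(x)=1+\eps\xi(x),\qquad (t,x)\in\R\times\R/\ell\Z .
\end{equation}
Here $\xi$ is a smooth stationary Gaussian noise and $\eps$ is small. The plane wave is unstable to all wavenumbers $0<|k|<2$. Simulations \cite{AZ} and fiber experiments \cite{Kr} indicate that the solution then approaches a statistically stationary state, the standard example of integrable turbulence \cite{Z}.

We want to describe this state and, above all, the limit of the wave-action spectrum
\[
\mathsf S_t=\sum_{k\in2\pi\Z/\ell}\E|\hat u(t,k)|^2\,\delta_k,\qquad \hat u(t,k)=\frac1\ell\int_0^\ell u(t,x)e^{-ikx}\dd x .
\]
What is known about this limit is numerical. Agafontsev and Zakharov \cite{AZ} found that the initial peak at $k=0$ disappears and gives way to a power law $|k|^{-\alpha}$ with $\alpha\approx2/3$. They also found a nearly exponential decay at large $k$ and a Rayleigh law for $|u|$, and asked for a theoretical explanation. The same statistics were reproduced numerically in \cite{Ge} by multi-soliton bound states with random phases, which form a soliton condensate in the sense of \cite{ET}. Congy and El \cite{CE} take the Rayleigh law as an input to obtain one-point distributions for other initial data, and name the correlation function and the power spectrum as the next problem. Rigorous results on large soliton ensembles \cite{GGMN,GMM} concern deterministic limits and small fluctuations around them. For fixed $\ell$ and $\eps\to0$, one sees recurrence instead of turbulence \cite{GS}.

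We determine the law of the limiting field, and with it the correlation function and the spectrum. This proves that the peak disappears and that the spectrum diverges at $k=0$. It also shows that the tail is not exponential. We do not determine the exact exponent of the divergence.

The field is identified through its moments. After the phases have averaged out, the moments are the coefficients at infinity of certain harmonic functions of the spectral parameter. The instability forces these functions to vanish on the segment $[0,i]$, which closes the moment equations. The Darboux-type identity behind this is related to the spectrality property of \cite{KS}, and our reduction of general moments to a generating family is a simple analogue of results in \cite{BBS,NS}. The closed equations are solved by a Loewner evolution with noise on a Lie group. Such evolutions were introduced in conformal field theory \cite{BGLW,ABI}.

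Section \ref{sec:main} states the results. The limiting field and its spectrum are studied in section \ref{sec:second}. Moments are shown to converge in section \ref{sec:higher}, and the field itself in section \ref{sec:tight}. The appendix treats the limit $t\to\infty$ and the Lax spectrum of $u_0$.

\section{Main results}\label{sec:main}

\paragraph{Assumption on the noise.}
Let $\gamma>0$ be a Schwartz function and let $g_k$ be independent standard circular Gaussian variables. We take
\begin{equation}\label{noise}
\xi(x)=\ell^{-1/2}\sum_{k\in2\pi\Z/\ell}\gamma(k)g_ke^{ikx},\qquad 0<\eps\le\ell^{-4},\qquad \log(1/\eps)=o(\ell).
\end{equation}

\paragraph{Convergence results.}
Let $W_\tau$ be a Brownian motion in $\R^3$ with covariance $\frac\tau2I$. The variable $\tau\in[0,1]$ is unrelated to $t$, and superscripts denote components. Define $W_\tau(x)\in\R^3$ and $R_\tau(x)\in SO(3)$, for $x\in\R$, by the It\^o system
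\begin{equation}\label{sys}
\dd W_\tau(x)=R_\tau(x)\dd W_\tau,\qquad \partial_xR_\tau(x)=2Q_\tau(x)\times R_\tau(x),\qquad Q_\tau(x)=W_\tau(x)\times e_3,
\end{equation}
with $W_0(x)=0$ and $R_\tau(0)=I$. The limiting field is
\[
\Psi(x)=W_1^1(x)-iW_1^2(x).
\]

\begin{theorem}[Convergence of processes]\label{thm:conv}
For each $\ell$, as $t\to\infty$, the field $u(t,\cdot)$ converges in law in $C^\infty(\R)$ and $\mathsf S_t$ converges weakly. As $\ell\to\infty$, these limits converge to $\Psi$ and to the spectral measure of $\Psi$, respectively. The field $\Psi$ is stationary and ergodic, and $\Psi(x)$ is a standard circular Gaussian variable.
\end{theorem}

\paragraph{Wave-action spectrum.}
Set $\rho(x)=\E R_1^{11}(x)$. This function is even and positive definite, so $\rho(x)=\int e^{ikx}\nu(\dd k)$ for a probability measure $\nu$.

\begin{theorem}[Correlation function and spectrum]\label{thm:spec}
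There are constants $c,C>0$ such that the following hold.
\begin{enumerate}
\item[(i)] The spectral measure of $\Psi$ has a density $S$, and
\[
\cC(x):=\E\Psi(x)\overline{\Psi(0)}=\int_0^1\rho(\sqrt\tau x)\dd\tau,\qquad S(k)=|k|\int_{|q|>|k|}\frac{\nu(\dd q)}{q^2}.
\]
\item[(ii)] For all $0<\kappa\le1$,
\[
\int_\R\Big(1+\frac{|k|}\kappa\Big)^{-3/4}S(k)\dd k\ge c\sqrt\kappa .
\]
In particular $\limsup_{k\to0}|k|^{1/2}S(k)>0$ and $\cC\notin L^2(\R)$.
\item[(iii)] For all large $|k|$, we have $\exp(-C|k|^{2/3})\le S(k)\le\exp(-c|k|^{2/3})$.
\end{enumerate}
\end{theorem}

By (i), no part of the condensate survives and $\cC(x)\to0$. By (ii), the decay cannot be as fast as the law $1/|x|$ reported in \cite{AZ}, and any power law $S(k)\sim|k|^{-\alpha}$ at the origin has $\alpha\ge1/2$. This is compatible with the measured value $2/3$. We expect the true exponent to be $1/2$, but we have no proof of a matching upper bound. Note also that $t\to\infty$ is taken before $\ell\to\infty$. The opposite order is not treated.

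In contrast with the field, the intensity has very small fluctuations at large scales.

\begin{corollary}[Hyperuniformity]\label{cor}
The variance of $\int_0^x|\Psi(y)|^2\dd y$ is at most $2$ and tends to $1$ as $x\to\infty$.
\end{corollary}

\section{Analysis of second-order moments}\label{sec:second}

\subsection{Construction and Lax structure}
Let $\sigma$ be the vector of Pauli matrices. Dot products on $\C^3$ are bilinear. To a function $u$ we associate $Q=(-\im u,-\re u,0)$, so that $\Psi$ corresponds to $Q_1$ in \eqref{sys}. The transfer matrix $T(x,\lambda)$ and the Lax vector $L(x,\lambda)\in\C^3$ solve
\begin{equation}\label{lax}
\partial_xT=-i(\lambda e_3+Q)\cdot\sigma\,T,\quad T(0,\lambda)=I,\qquad\qquad \partial_xL=2(\lambda e_3+Q)\times L .
\end{equation}
There is a unique formal solution $L=e_3+\sum_{k\ge1}\Lambda_k\lambda^{-k}$ with $L\cdot L=1$ \cite{FT}. Its coefficients are real differential polynomials in $u,\bar u$, they generate all such polynomials, and
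\begin{equation}\label{ode}
\Lambda_1=Q,\qquad \partial_x\Lambda_k=2e_3\times\Lambda_{k+1}+2\Lambda_1\times\Lambda_k .
\end{equation}

Since $R$ is orthogonal, the map $Q\mapsto R$ is globally Lipschitz from $L^2(-X,X)$ to $L^\infty(-X,X)$. Hence \eqref{sys} has a unique strong solution. It is smooth in $x$, because
\begin{equation}\label{mb}
\partial_x\dd W_\tau(x)=2Q_\tau(x)\times\dd W_\tau(x).
\end{equation}
By L\'evy's theorem each $W(x)$ is a Brownian motion, so $\Psi(x)$ is Gaussian and $\theta_x:W\mapsto W(x)$ preserves Wiener measure. Uniqueness gives $\theta_{x+y}=\theta_x\theta_y$, so $\Psi$ is stationary. It also shows that the system commutes with $O(2)$ acting on the first two coordinates, and with the scaling $W_\tau(x)\mapsto a^{-1}W_{a^2\tau}(x/a)$. In particular $R_\tau(x)$ has the law of $R_1(\sqrt\tau x)$.

Let $T_\tau(x,z)$ be the transfer matrix of $Q_\tau$. Then $R_\tau(x)$ is the rotation induced by $T_\tau(x,0)\in SU(2)$. A \emph{characteristic} is a solution of $\dd z_\tau=-\dd\tau/(2z_\tau)$. The one that reaches $z\notin[-i\sqrt\tau,i\sqrt\tau]$ at time $\tau$ starts from $s_\tau(z)=z\sqrt{1+\tau/z^2}$. We write $s=s_1$. Define $G_\tau(x,z)\in SL_2(\C)$ by solving, along characteristics,
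\begin{equation}\label{G}
\dd G=\dd\Gamma\,G,\qquad \dd\Gamma=-\frac{i}{2z_\tau}\dd W_\tau(x)\cdot\sigma-\frac{3\,\dd\tau}{16z_\tau^2},\qquad G_0=I .
\end{equation}
This matrix is analytic in $z$, tends to $I$ at infinity, and is unitary for real $z$.

\begin{lemma}\label{lem:fact}
We have $T_\tau(x,z)=G_\tau(x,z)\,e^{-ixs_\tau(z)\sigma_3}\,G_\tau(0,z)^{-1}$.
\end{lemma}
\begin{proof}
Along a characteristic, put $\mathcal U=-i(z_\tau e_3+Q_\tau)\cdot\sigma$ and $Z=\mathcal UG+iz_0G\sigma_3$. It\^o's formula gives $\dd Z=\dd\Gamma Z+([\mathcal U,\dd\Gamma]+\dd\mathcal U+\dd\mathcal U\dd\Gamma)G$. With $\dd W=\dd W_\tau(x)$,
\[
[\mathcal U,\dd\Gamma]=-i\Big(e_3\times\dd W+\frac{Q\times\dd W}{z_\tau}\Big)\cdot\sigma,\quad
\dd\mathcal U=\frac{i\sigma_3\dd\tau}{2z_\tau}+i(e_3\times\dd W)\cdot\sigma,\quad
\dd\mathcal U\dd\Gamma=-\frac{i\sigma_3\dd\tau}{2z_\tau}.
\]
By \eqref{mb}, these add up to $\partial_x\dd\Gamma$. Thus $Z$ and $\partial_xG$ solve the same linear equation and vanish at $\tau=0$. Hence $\partial_xG=Z$, which is the claim.
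\end{proof}

Define $L_\tau$ by $L_\tau\cdot\sigma=G_\tau\sigma_3G_\tau^{-1}$. By the lemma, $L_1(x,\lambda)$ solves \eqref{lax}, so its Laurent coefficients are the $\Lambda_k$ evaluated on $\Psi$. Along a characteristic, $N=L_\tau/z_\tau$ is a martingale:
\begin{equation}\label{N}
\dd N=z_\tau^{-1}\,\dd W_\tau(x)\times N .
\end{equation}

\begin{lemma}\label{lem:an}
Let $r=(4+|x|)^{-1/2}$ and $p<\infty$. Then $\E\sup_{|z|\le r/2}\|T_1(x,z)\|^p\le C_p$.
\end{lemma}
\begin{proof}
The function $f=\tr G^*G$ satisfies $\dd f=\im(z_\tau^{-1})\tr(G^*\dd W\cdot\sigma\,G)+\frac34\im(z_\tau^{-1})^2f\dd\tau$. Hence $\E\|G_1\|^p\le C\exp(C_p\int_0^1\im(z_\tau^{-1})^2\dd\tau)$. For $z=re^{i\phi}$, the integral is at most
\[
\int_0^\infty\big(\im(e^{2i\phi}+v)^{-1/2}\big)^2\dd v\le C+\int_0^2\frac{\dd v}{|e^{2i\phi}+v|}\le C+C\log\frac1{|\cos\phi|}.
\]
On this circle $|x\im s(z)|\le C$ and $|1+z^2/r^2|=2|\cos\phi|$. By Lemma \ref{lem:fact}, the entire function $(1+z^2/r^2)^jT_1(x,z)$ is therefore bounded in $L^p$ on the circle when $j$ is large. Apply Cauchy's formula.
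\end{proof}

\subsection{Ergodicity}

\begin{proposition}\label{prop:erg}
The flow $\theta_x$ is ergodic.
\end{proposition}
\begin{proof}
If $F=\E F+\int H_\tau\cdot\dd W_\tau$ is invariant, then
\begin{equation}\label{H}
H_\tau\circ\theta_x=R_\tau(x)H_\tau\quad\text{for all }x
\end{equation}
holds for almost every $\tau$. If $F$ is not constant, scaling gives a nonzero solution $H$ of \eqref{H} at $\tau=1$. Since $|H|$ is invariant, we may assume $|H|\le1$. From now on $H_\tau$ denotes the rescaled copy of $H$. It is adapted, satisfies \eqref{H}, and tends to $H$ in $L^2$ as $\tau\to1$. Put $\mathfrak h=\E|H|^2>0$.

Fix $K$ large and $\delta$ small, and let $x\to\infty$. Set $h=K/x$, $\tau_0=1-3h$, $z=\delta x^{-1/2}$, $n=H_{\tau_0}$ and $n'=n\circ\theta_x$. For $\tau\in[\tau_0,1]$ and real $y$, define
\[
m_\tau(y)=\tfrac12\tr\big[T_\tau(x,y)\,(n\cdot\sigma)\,T_\tau(x,-y)^{-1}(n'\cdot\sigma)\big],\qquad
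a_\tau(y)=\tfrac12\tr\big[T_\tau(x,y)T_\tau(x,-y)^{-1}\big].
\]
Both are real and even in $y$, with $|m_\tau|\le|n|^2$ and $|a_\tau|\le1$. By \eqref{H}, $m_\tau(0)=n'\cdot R_\tau(x)n=|n|^2+o(1)$ in $L^1$, uniformly in $\tau$.

\emph{Step 1: a drift identity.} View $SU(2)$ as the unit quaternions in $\R^4$. Along a real characteristic, write $q_0=T_\tau(x,0)$ and $q_\pm=T_\tau(x,\pm z_\tau)=q_0(\alpha_\pm+v_\pm)$, with $\alpha_\pm\in\R$ and $v_\pm\in\R^3$. Since $\dd W(x)\cdot\sigma=q_0(\dd W\cdot\sigma)q_0^{-1}$, Lemma \ref{lem:fact} and \eqref{G} give
\[
q_0^{-1}\dd q_\pm=\pm\frac{\dd W\times v_\pm}{z_\tau}-\frac{v_\pm\dd\tau}{2z_\tau^2}.
\]
The symmetric product $q_+\odot q_-$ therefore has drift $-(2z_\tau^2)^{-1}\big(q_+\odot q_--a_\tau(z_\tau)\,q_0\otimes q_0+(v_+\cdot v_-)I_4\big)$. Now $m_\tau$ is the pairing of $q_+\odot q_-$ with a traceless symmetric form, so $m_\tau(z_\tau)/z_\tau$ has drift $a_\tau(z_\tau)m_\tau(0)/(2z_\tau^3)$. For the characteristic that reaches $z$ at a time $\tau_1\in[\tau_0,1]$, we obtain
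\[
\E m_{\tau_1}(z)=\frac z{z_{\tau_0}}\E m_{\tau_0}(z_{\tau_0})+\int_{\tau_0}^{\tau_1}\frac z{2z_\tau^3}\E\big[a_\tau(z_\tau)m_\tau(0)\big]\dd\tau .
\]

\emph{Step 2: an upper bound.} The weights on the right add up to $1$. By evenness, Lemma \ref{lem:an} and scaling, the left side is at least $\mathfrak h-C\delta^2-o(1)$. Hence
\[
\int_{\tau_0}^{\tau_1}\frac z{2z_\tau^3}\E\big[(1-a_\tau(z_\tau))|n|^2\big]\dd\tau\le C\delta^2+o(1).
\]
The integrand is nonnegative. Integrate in $\tau_1$, and keep only $\tau\in[\tau_0,\tau_0+h]$ and $\tau_1-\tau\in[h,2h]$. Writing $\langle\cdot\rangle$ for the average over these $\tau$ and over $y^2\in z^2+[h,2h]$, we get
\begin{equation}\label{up}
\big\langle\E\big[(1-a_\tau(y))|n|^2\big]\big\rangle\le C\delta\sqrt K+o(1).
\end{equation}

\emph{Step 3: a lower bound.} Let $O=G_\tau(0,y)^{-1}G_\tau(0,-y)\in SU(2)$ and $O'=O\circ\theta_x$. Lemma \ref{lem:fact} gives
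\[
a_\tau(y)=\re\big[e^{-2ixs_\tau(y)}O_{11}\bar O'_{11}+O_{12}\bar O'_{12}\big].
\]
Differentiating \eqref{G} shows that $\E\|\partial_yG_\tau\|^2\le C\int_0^\infty y^2(y^2+v)^{-3}\dd v\le C/y^2$. One integration by parts in $y^2$ then bounds the contribution of the first term by $C/(xh)=C/K$.

Since $|n|$ is invariant, the second term contributes at most $\E[|n|^2|O_{12}|^2]$. Here $2|O_{12}|^2=1-L_\tau(0,y)\cdot L_\tau(0,-y)$. By \eqref{N}, $z_\tau^{-4}L_\tau(0,z_\tau)\cdot L_\tau(0,-z_\tau)$ is a martingale. So for fixed $\tau'<1$, the conditional expectation of $L_\tau(0,y)\cdot L_\tau(0,-y)$ given the path up to $\tau'$ is $O(y^4)$. Approximating $n$ by $H_{\tau'}$, we find $\E[|n|^2|O_{12}|^2]\to\mathfrak h/2$.

The left side of \eqref{up} is thus at least $\mathfrak h/2-C/K-o(1)$. This is a contradiction if we take $K$ large and then $\delta$ small.
\end{proof}

\subsection{Correlation function and small wavenumbers}

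\begin{proof}[Proof of Theorem \ref{thm:spec}(i) and Corollary \ref{cor}]
The It\^o isometry and scaling give
\[
\E[W_1(x)W_1(0)^\top]=\frac12\int_0^1\E R_1(\sqrt\tau x)\dd\tau .
\]
By $O(2)$ symmetry, $\E R_1$ is diagonal and its first two entries are equal. This yields the formula for $\cC$. The diagonal entries are even and positive definite, since $R_1(x)R_1(y)^\top$ has the law of $R_1(x-y)$. The spectral measure of $\Psi$ is thus the law of $\sqrt\tau q$, with $\tau$ uniform on $[0,1]$ and $q$ independent with law $\nu$. Away from $0$, this law has the stated density. There is no atom at $0$, because $\Psi$ is centered and ergodic.

The same argument shows that $W_1^3(x)$ has a spectral density. By \eqref{mb} and It\^o's formula, $\partial_xW_1^3=|\Psi|^2-1$. Since $W_1^3(x)$ has variance $1/2$ and its correlation tends to $0$, the corollary follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spec}(ii)]
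We use a Bogoliubov-type inequality. The operators $V_xf=(T_1(x,0)^{-1})^{\otimes2}f\circ\theta_x$ form a unitary group on square-integrable random elements of $\C^2\otimes\C^2$. Let $e=(1,0)\otimes(1,0)$. For $T\in SU(2)$ inducing the rotation $R$, we have $\re T_{11}^2=(R^{11}+R^{22})/2$. So the symmetrized spectral measure of $e$ is $\nu$.

Let $z=\sqrt\kappa$, and let $v$ be the tensor product of the first columns of $G_1(0,z)$ and $G_1(0,-z)$. Since $s(-z)=-s(z)$, the two phases in Lemma \ref{lem:fact} cancel:
\[
V_xv=\big(T_1(x,0)^{-1}T_1(x,z)\otimes T_1(x,0)^{-1}T_1(x,-z)\big)v .
\]
Lemma \ref{lem:an}, together with the bound $\|T_1(x,z)-T_1(x,0)\|\le|zx|$ for $|x|\le1$, gives $\|V_xv-v\|^2\le C\kappa|x|$. The spectral measure $\nu_v$ of $v$ therefore satisfies $\nu_v(|k|>K)\le C\kappa/K$, whence $\int(1+|k|/\kappa)^{3/4}\dd\nu_v\le C$.

By \eqref{G}, the mean of $v$ evolves along the characteristic with the matrix $z_\tau^{-2}(-\frac38+\frac18\sum_a\sigma_a\otimes\sigma_a)$. This matrix acts on $e$ as $-1/(4z_\tau^2)$, so $\langle v,e\rangle=(z/s(z))^{1/2}$. By the Cauchy--Schwarz inequality,
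\[
\sqrt{\kappa/2}\le|\langle v,e\rangle|^2\le C\int(1+|q|/\kappa)^{-3/4}\nu(\dd q).
\]
Replacing $q$ by $\sqrt\tau q$ increases the integrand, which proves the inequality. Finally, if $S(k)=o(|k|^{-1/2})$ at the origin or if $S\in L^2$, the integral in (ii) would be $o(\sqrt\kappa)$.
\end{proof}

\subsection{Large wavenumbers}

\begin{proof}[Proof of Theorem \ref{thm:spec}(iii)]
Let $\mathfrak m_n=\int k^{2n}S(k)\dd k=\E|\partial_x^n\Psi(0)|^2$. We first show that
\begin{equation}\label{mom}
c^{n+1}(n!)^3\le\mathfrak m_n\le C^{n+1}(n!)^3\qquad\text{for even }n .
\end{equation}

Expanding \eqref{N} at infinity shows that $\Lambda_k$ is a sum of iterated It\^o integrals of order at most $k$. Cauchy's formula on $|\lambda|=2$ and hypercontractivity \cite{J} give
\begin{equation}\label{Lp}
\|\Lambda_k\|_{L^p}\le C(2\sqrt p)^k,\qquad\text{and also}\qquad\|\Lambda_k\|_{L^p}\le C_p2^k .
\end{equation}
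Put $\|\Lambda\|_r=\sum_{k\ge1}|\Lambda_k|r^{-k}$ and $r_*=\inf\{r\ge1:\|\Lambda(0)\|_r\le1\}$. Markov's inequality with $p=cr^2$ gives $\mathbb P(r_*>r)\le Ce^{-cr^2}$. In the norm $\|\cdot\|_r$, \eqref{ode} is a polynomial differential equation whose vector field is $O(r)$ on the complex ball of radius $2$. Its solution is therefore analytic in $|x|\le c/r_*$, with $|Q|\le2r_*$ there. Hence $|\partial_x^n\Psi(0)|\le n!(Cr_*)^{n+1}$, which gives the upper bound.

The variable $\partial_x^nW_1^1(0)$ has chaos order at most $n+1$. Let $f$ be the kernel of its top component and $\omega_\tau=\tau e_1$. Then $\mathfrak m_n\ge(n+1)!\|f\|^2\ge(n+1)!\,2^{-n-1}\langle f,\omega^{\otimes(n+1)}\rangle^2$. Top components obey ordinary calculus, so this pairing is the same derivative for the deterministic solution of \eqref{mb} driven by $\omega$. That solution is $\partial_\tau W=(\cos\Theta(x\tau),0,\sin\Theta(x\tau))$, where
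\[
(y\Theta')'=2\cos\Theta,\qquad\Theta(0)=0,\qquad W_1^1(x)=\tfrac12\Theta'(x).
\]
The odd series $\vartheta(y)=-i\Theta(iy)=\sum a_jy^j$ solves $(y\vartheta')'=2\cosh\vartheta$. Its coefficients are nonnegative, with $a_1=2$ and $j^2a_j\ge\sum_ia_ia_{j-1-i}$ for odd $j\ge3$. Since $\sum_{i\text{ odd}}i(j-1-i)\ge(j-1)^3/12\ge2j^3/81$, induction gives $a_j\ge10j5^{-j}$ for odd $j$. The pairing equals $\pm(n+1)!a_{n+1}/2$, which proves the lower bound.

By the Chebyshev and Paley--Zygmund inequalities, \eqref{mom} implies $e^{-CK^{2/3}}\le\int_K^\infty S\le e^{-cK^{2/3}}$ for large $K$. By (i), $S(k)/k$ is nonincreasing on $(0,\infty)$. Thus $S(k)\le2\int_{k-1}^kS$ for $k\ge2$, and $\int_k^{Ak}S\le A^2kS(k)$. Taking $A$ large gives the pointwise bounds.
\end{proof}

\section{Analysis and convergence of higher moments}\label{sec:higher}

\subsection{Closed moment equations}
The commuting flows of the integrable hierarchy are generated by the derivations $X_\mu=\sum_{k\ge0}X_k\mu^{-k-1}$, where \cite{FT}
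\begin{equation}\label{X}
X_\mu Q=L(\mu)\times e_3,\qquad X_\mu L(\lambda)=\frac{L(\mu)\times L(\lambda)}{\lambda-\mu}.
\end{equation}
Give $\partial_x^ju$ weight $j+1$. Then $\Lambda_k$ has weight $k$, and $X_k$ raises weights by $k$. Define
\[
B(\lambda)=L^3(\lambda)+iL^1(\lambda)=1+\sum_{k\ge1}b_k\lambda^{-k}.
\]
If $F$ is a polynomial in the coefficients of a formal series $\lambda+\beta_1+\beta_2\lambda^{-1}+\cdots$, we set
\[
\Phi_F(\mu)=B(\mu)\,F\big((\lambda-\mu)B(\lambda)\big).
\]
Consider the following properties of a linear functional $\mathsf E$ on differential polynomials with $\mathsf E1=1$.
\begin{enumerate}
\item[(A)] $\mathsf E$ vanishes on the range of every $X_k$.
\item[(B)] For every $F$, there is a polynomial $p$ such that $\mathsf E\Phi_F(\mu)$ is the Laurent series of $s'(\mu)p(s(\mu))$ at infinity.
\end{enumerate}

\begin{lemma}\label{lem:uniq}
At most one functional satisfies (A) and (B).
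\end{lemma}
\begin{proof}
We first show that, modulo the ranges of the $X_k$, every differential polynomial is a polynomial in the $b_k$. In a fixed weight, we use descending induction on the number of factors, so only the linear parts of $X_k$ and $b_k$ matter. With $D=i\partial_x/2$, these are $X_ku=iD^ku$ and $b_{k+1}=(\overline{D^ku}-D^ku)/2$.

Identify terms having $p$ factors $u$ and $q$ factors $\bar u$ with polynomials that are symmetric in the symbols $\kappa_1,\dots,\kappa_p$ of $D$, and separately in the symbols $\kappa'_1,\dots,\kappa'_q$ of $\bar D$. Then $X_k$ is multiplication by $i(\sum\kappa_j^k-\sum\kappa_j'^k)$. Taking $k=0$ removes all terms with $p\ne q$. For $p=q$, the quotient by these multiples is the ring generated by the power sums of $\kappa$. Products of $2p$ of the $b_k$ span the polynomials that are symmetric in all $2p$ variables, and these map onto the quotient.

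It remains to determine $\mathsf E$ on polynomials in the $b_k$, by induction on the weight $n$. Let $F$ have weight $d<n$. Since $\beta_j=b_j-\mu b_{j-1}$, the nonnegative powers of $\mu$ in $\Phi_F$ have coefficients of weight at most $d$. Their means determine $p$, and hence all of $\mathsf E\Phi_F$. The coefficient of $\mu^{-k}$ in $\Phi_F$ has the form $b_kF(b)+\sum_{j\ge1}b_{k+j}F_j(b)$. Descending induction on $k=n-d$ now determines every $\mathsf E[b_kF(b)]$ of weight $n$.
\end{proof}

\begin{lemma}\label{lem:psi}
The moments of $\Psi$ satisfy (A) and (B).
\end{lemma}
\begin{proof}
Let $N_j$ solve \eqref{N} at $x=0$ along distinct characteristics $z_j$, and note that
\begin{equation}\label{zz}
\dd(z_i-z_j)=\frac{z_i-z_j}{2z_iz_j}\dd\tau .
\end{equation}
The product $N_0\times N_j$ has drift $N_0\times N_j/(2z_0z_j)$. By \eqref{zz} and the Jacobi identity, $\delta N_j=N_0\times N_j/(z_j-z_0)$ satisfies
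\[
\dd\,\delta N_j=z_j^{-1}\big(\dd W\times\delta N_j+\delta(\dd W)\times N_j\big),\qquad\delta(\dd W)=z_0^{-1}\dd W\times N_0 .
\]
Extend $\delta$ to $N_1\otimes\dots\otimes N_n$ by the Leibniz rule. Since $\delta(\dd W)$ is an antisymmetric matrix times $\dd W$, its covariations with $\dd W$ cancel in pairs. So $\E\,\delta(N_1\otimes\dots\otimes N_n)$ solves a linear homogeneous equation with zero initial value, and it vanishes. At $\tau=1$, $\delta$ is a multiple of $X_\mu$, which proves (A).

Next, $(i,0,1)$ is a null vector. Hence the martingales $Z_j=(i,0,1)\cdot N_j$ satisfy $\dd Z_i\dd Z_j=-Z_iZ_j\dd\tau/(2z_iz_j)$. By \eqref{zz}, $\prod_jZ_j\prod_{i<j}(z_i-z_j)$ is a martingale. Since $s'(\lambda)=\lambda/s(\lambda)$, this gives
\[
\E\prod_jB(\lambda_j)=\prod_js'(\lambda_j)\prod_{i<j}\frac{s(\lambda_i)-s(\lambda_j)}{\lambda_i-\lambda_j}.
\]
Thus $\E[B(\mu)\prod_j(\lambda_j-\mu)B(\lambda_j)]$ equals $s'(\mu)\prod_j(s(\lambda_j)-s(\mu))$ times a factor independent of $\mu$. Expanding in the $\lambda_j$ proves (B).
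\end{proof}

\subsection{Harmonic functions attached to a periodic ensemble}
For an $\ell$-periodic potential, let $M(\lambda)=T(\ell,\lambda)$ and $\Delta=\tr M$. The Lax spectrum is $\Sigma=\Delta^{-1}([-2,2])$. An \emph{ensemble} of $u_0$ is a compactly supported probability measure on $C^\infty(\R/\ell\Z)$ with two properties. All potentials in its support have the same $\Delta$ as $u_0$. Moreover, it is invariant under translations and under the Hamiltonian flows of $\re\Delta(\mu)$ and $\im\Delta(\mu)$, for all $\mu$. In the rest of this section, $\E$ is the mean over an ensemble, with observables evaluated at $x=0$.

Let $\eta=\im\mu>0$ and $\Delta(\mu)^2\ne4$. Choose one of the two eigenlines of $M(\mu)$, and let $P$ be the orthogonal projection onto it. Define $L(\mu)$ by requiring that $L(\mu)\cdot\sigma$ be $1$ on this line and $-1$ on the other. We use the following standard facts \cite{FT}. Off $\Sigma$ we choose the expanding line, and then the formal series for $L$ is the asymptotic expansion of $L(iy)$ as $y\to\infty$. The vector field $X_\mu$ in \eqref{X} is a constant multiple, on the support, of the Hamiltonian vector field of $\Delta(\mu)$. Finally,
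\[
X_\mu M(\lambda)=[\mathcal V(\lambda),M(\lambda)],\qquad\mathcal V(\lambda)=-\frac i2\,\frac{L(\mu)\cdot\sigma}{\lambda-\mu}.
\]
In particular $\E X_\mu f=0$ for smooth $f$, and letting $\mu\to i\infty$ shows that $\E$ satisfies (A).

\begin{lemma}\label{lem:U}
For every $F$, there is a polynomial $h_F$ in $\mu$, the $\Lambda_k$ and the entries of $\eta P$, vanishing when $\eta P=0$, such that $U=\E h_F$ satisfies
\[
\partial_\mu U=\tfrac12\E\Phi_F(\mu).
\]
The function $U$ is locally harmonic and changes sign when the eigenlines are exchanged, so $|U|$ is subharmonic in the upper half-plane. For $F=\beta_1^j$, we have $|h_F|\le C\eta(|b_1|+|\mu|)^j$.
\end{lemma}
\begin{proof}
Let $\cD=\partial_\mu+iX_\mu$, so that $\partial_\mu\E h=\E\cD h$. Let $\varphi(\lambda)$ be a holomorphic eigenvector of $M(\lambda)$ that spans the chosen line at $\lambda=\mu$. Modulo $\varphi(\lambda)$, we have $X_\mu\varphi(\lambda)=\mathcal V(\lambda)\varphi(\lambda)$, which tends to $i\varphi'(\mu)$ as $\lambda\to\mu$. Hence $\cD\varphi=0$ modulo $\varphi$. A vector $\chi\perp\varphi$ is an eigenvector of $M(\bar\mu)=(M(\mu)^*)^{-1}$, so $\cD\chi=\frac i{4\eta}L(\mu)\cdot\sigma\,\chi$ modulo $\chi$. Differentiating $P\varphi=\varphi$ and $P\chi=0$ gives $\cD P=-\frac i{4\eta}(I+L(\mu)\cdot\sigma-2P)$. Since $\cD\eta=-i/2$, we obtain
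\begin{equation}\label{DP}
\cD(\eta P)=-\tfrac i4\big(I+L(\mu)\cdot\sigma\big).
\end{equation}

Rotate the basis so that $L\cdot\sigma=\left(\begin{smallmatrix}A&\tilde B\\B&-A\end{smallmatrix}\right)$, with $A=L^2$ and $\tilde B=L^3-iL^1$. Suppose $\varphi=(1,w)^\top$, and set $\varkappa=(1+A(\mu))/2$. Then $\cD w=0$ and $B(\mu)=2\varkappa w$. For row vectors $v$, put $L[v]=Bv_2^2+2Av_1v_2-\tilde Bv_1^2$, and let $L[v,v']$ be the associated bilinear form. With $f=(0,1)$ and $g=(-w,1)$, define
\[
v_t=(\lambda-\mu)f+tg,\qquad Y_t(\lambda)=\frac{L(\lambda)[v_t]}{\lambda-\mu},\qquad t_*=2i\eta P_{11},\qquad h_F=w\int_0^{t_*}F(Y_t)\dd t .
\]
As a formal series, $Y_t=\lambda+(b_1-\mu+2t)+O(\lambda^{-1})$, and $Y_0=(\lambda-\mu)B(\lambda)$. Since $wt_*=2i\eta P_{21}$ and $t_*g=2i\eta(-P_{21},P_{11})$, the function $h_F$ is a polynomial of the stated form and obeys the stated bound.

Write $\mathsf L=L(\mu)\cdot\sigma$. We have $g\mathsf L=-g$ and $f\mathsf L=f-2\varkappa g$, so $v_t\mathsf L=-v_t+2(\lambda-\mu)(f-\varkappa g)$. By \eqref{X},
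\[
\cD\big(L(\lambda)[v_t]\big)=\frac{L(\lambda)[v_t\mathsf L,v_t]}{\lambda-\mu}-2L(\lambda)[f,v_t]=-\frac{L(\lambda)[v_t]}{\lambda-\mu}-2\varkappa L(\lambda)[g,v_t].
\]
Thus $\cD Y_t=-\varkappa\,\partial_tY_t$, while \eqref{DP} gives $\cD t_*=\varkappa$. It follows that $\cD h_F=\varkappa wF(Y_0)=\frac12\Phi_F(\mu)$. By \eqref{DP} this is an algebraic identity, so it extends to the case $P_{11}=0$.

The function $\E\Phi_F$ is locally holomorphic, so $U$ is harmonic. Exchanging the eigenlines reverses the sign of $B(\mu)$. The sum of the two branches of $U$ is therefore single-valued and antiholomorphic. It is bounded near the zeros of $\Delta^2-4$ and tends to $0$ on the real axis, so it vanishes identically.
\end{proof}

\begin{lemma}\label{lem:coef}
Let $U_\ell$ be functions on the upper half-plane with $|U_\ell|\le\sM_\ell(1+|\mu|)^d\im\mu$. Assume that for every $N$ they are harmonic in the region $\im\mu>g(\re\mu)$, where $g(\alpha)=C_N(1+\alpha^2)^{-N}$ and $C_N\ge1$. Then each coefficient in the asymptotic expansion of $\partial_\mu U_\ell(iy)$, $y\to\infty$, is $O(\sM_\ell)$. If $\sM_\ell$ is bounded and $U_\ell\to U$ off $[0,i]$, these coefficients converge to those of $\partial_\mu U$.
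\end{lemma}
\begin{proof}
Let $\chi$ be a smooth cutoff equal to $0$ for $\im\mu\le2g$ and to $1$ for $\im\mu\ge3g$. The Laplacian $f$ of $\chi U_\ell$ is supported in the layer in between. By interior estimates, $|f|\le C\sM_\ell(1+|\mu|)^d/g$ there. The difference between $\chi U_\ell$ and the Green potential of $f$ is harmonic, has polynomial growth and vanishes on $\R$, so it is a polynomial. The coefficient of $\mu^{-k-1}$ is therefore $\frac1{4\pi}\int(\zeta^k-\bar\zeta^k)f(\zeta)\dd^2\zeta$. For large $N$, its integrand is dominated by $\sM_\ell$ times a fixed integrable function. Both claims follow, for the polynomial part as well, by dominated convergence.
\end{proof}

\subsection{Passage to the limit}

\begin{proposition}\label{prop:mom}
Let $\ell\to\infty$, and let the data $u_0$ have the properties listed in Lemma \ref{lem:spec}. For any choice of ensembles of $u_0$, the mean of every differential polynomial converges to its mean for $\Psi$.
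\end{proposition}
\begin{proof}
\emph{Step 1: moment bounds.} By Lemma \ref{lem:spec}(a), Lemma \ref{lem:coef} applies to the functions of Lemma \ref{lem:U}. For $F=\beta_1^j$ with $j\le d$, we may take $\sM_\ell=C(1+\E|b_1|^d)$. The coefficient of $\mu^{-1}$ in
\[
\E[B(\mu)b_1^d]=\sum_{j=0}^d\binom dj\mu^{d-j}\,\E\Phi_{\beta_1^j}(\mu)
\]
is $\E b_1^{d+1}$. Since $b_1=iQ^1$, we obtain $\E|Q^1|^{d+1}\le C(1+\E|Q^1|^d)$ for odd $d$. So all moments of $Q^1$ are bounded uniformly in $\ell$. The same then holds for $u$, since $X_0$ generates phase rotations.

The mean of $\Lambda^3_{2k+2}$ is determined by $\Delta$. It equals the spatial mean of this density for $u_0$, and is bounded. Up to a constant factor and a total derivative, the density is $|\partial_x^ku|^2$ plus monomials of weight $2k+2$ with at least four factors. The Gagliardo--Nirenberg inequalities follow from integration by parts, so they hold for stationary fields with absolute constants. They bound the mean of each such monomial by $\|\partial_x^ku\|_{L^2}^\beta$, with $\beta<2$, times a power of $\|u\|_{L^{2k+2}}$. Hence $\E|\partial_x^ku|^2$ is bounded for all $k$, and by interpolation so are all moments.

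\emph{Step 2: the boundary condition.} Pass to a subsequence along which all moments converge, and fix $F$. By Step 1, $|U_\ell|\le\sM(1+|\mu|)^d\im\mu$. By Lemma \ref{lem:spec}(a), a further subsequence converges off $[0,i]$ to a harmonic function $U$. We show that $U$ tends to $0$ at each interior point of this segment.

Near such a point, use as a coordinate a branch $s$ of $\sqrt{1+\mu^2}$, with value $s_0\in(0,1)$ at the point. Consider a small rectangle $|\im s|\le\delta$ whose vertical sides lie at distance $\delta+O(1/\ell)$, and at least $\delta$, from $s_0$, and satisfy $\cos(\ell\re s)=0$. Remove the discs of radius $\eps\ell^{-4}$ centered at the zeros $E$ of $\Delta^2-4$.

By Lemma \ref{lem:spec}(b), each $E$ is simple and is the only zero in $|s-E|<c\eps\ell^{-2}$. In that disc, $U_\ell$ is a bounded odd harmonic function of $\sqrt{s-E}$. Hence $|U_\ell|\le C/\ell$ on the boundaries of the removed discs. The function
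\[
\mathcal H=\frac{\re(s-s_0)^2}{\delta^2}+\frac{\log|\Delta^2-4|}{\delta\ell}
\]
is harmonic in the perforated rectangle. By Lemma \ref{lem:spec}(b), it is at least $-o(1)$ on the small circles. On the outer boundary its second term is $2|\im s|/\delta+o(1)$, so $\mathcal H\ge1-o(1)$ there. The maximum principle gives $|U_\ell|\le C\mathcal H+o(1)$. In the limit,
\[
|U|\le C\big(\delta^{-2}\re(s-s_0)^2+2\delta^{-1}|\im s|\big),
\]
and the right side tends to $0$ as $s\to s_0$.

\emph{Step 3: conclusion.} The map $\mu\mapsto s(\mu)$ sends the upper half-plane slit along $[0,i]$ onto the upper half-plane. As a function of $s$, $U$ is harmonic, locally bounded and of polynomial growth. It vanishes on $\R$, except possibly at one point. By reflection it is a harmonic polynomial, so $\partial_\mu U=s'(\mu)p(s(\mu))$. By Lemma \ref{lem:coef}, the limiting moments satisfy (B). They also satisfy (A), and Lemmas \ref{lem:uniq} and \ref{lem:psi} identify them.
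\end{proof}

\section{Proof of tightness and convergence of the field}\label{sec:tight}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
The stated properties of $\Psi$ were proved in section \ref{sec:second}. By Proposition \ref{prop:time}, the law of $u(t,\cdot)$ converges as $t\to\infty$ to the noise average of an ensemble $\mathsf m_{u_0}$. It is enough to show that $\mathsf m_{u_0}$ converges to the law of $\Psi$ whenever the data are as in Lemma \ref{lem:spec}. This gives convergence in probability with respect to the noise, and hence convergence of the average.

Stationarity and Proposition \ref{prop:mom} give tightness in $C^\infty(\R)$. Let $\Psi'$ be a limit point. It is stationary, and its differential polynomials have the same moments as those of $\Psi$. In particular, \eqref{Lp} holds for $\Psi'$. So the series for $L(0,\lambda)$ converges in every $L^p$ when $|\lambda|\ge3$.

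For real $\lambda$, its sum is a real unit vector, because $L\cdot L=1$. Bounded variables are determined by their moments. Hence $(L(0,\lambda))_{\lambda\ge3}$, and with it $(\Lambda_k(0))_{k\ge1}$, has the same law for $\Psi'$ as for $\Psi$. By \eqref{Lp}, \eqref{ode} and stationarity, $\|\Lambda(x)\|_3$ is almost surely locally bounded in $x$. Equation \eqref{ode} is locally Lipschitz in this norm, so $(\Lambda_k(0))$ determines the whole field. Thus $\Psi'$ has the law of $\Psi$.

Finally, the Fourier transform of $\mathsf S_t$ is the mean of $\ell^{-1}\int_0^\ell u(t,y+x)\overline{u(t,y)}\dd y$. This continuous functional is bounded by the conserved quantity $\ell^{-1}\int|u_0|^2$, which is uniformly integrable. By the above and the moment bounds, its mean converges as $t\to\infty$, and the limit tends to $\cC(x)$ as $\ell\to\infty$. L\'evy's continuity theorem concludes the proof.
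\end{proof}

\appendix
\section{Appendix}

\subsection{Long-time limit at fixed period}
The zeros of $\Delta^2-4$ are called periodic eigenvalues. We use three known results, valid in $H^N(\R/\ell\Z)$ for every $N\ge1$.
\begin{enumerate}
\item[(K1)] \cite[Theorems 1.1 and 2.1, Corollary 1.1]{KT}, \cite{KLTZ}. The zero potential, and every potential with simple periodic eigenvalues, has a connected open neighborhood that is a union of connected isospectral sets. This neighborhood carries real-analytic canonical coordinates $(z_n)_{n\in\Z}$, independent of $N$, in which those sets are the compact tori $|z_n|=\text{const}$. The flow is $\dot z_n=-i\omega_nz_n$, where the $\omega_n$ are real-analytic functions of the actions $I_n=|z_n|^2$.
\item[(K2)] \cite[Theorem 1.2]{KT}. Potentials with simple periodic eigenvalues form a residual set.
\item[(K3)] \cite[Theorems 1.2 and 1.4]{KLT}. Potentials whose non-real periodic eigenvalues are simple, and whose real ones are double, form an open, dense, path-connected set.
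\end{enumerate}

\begin{proposition}\label{prop:time}
Almost surely, $u_0$ lies in a chart given by (K1), and the Haar measure $\mathsf m_{u_0}$ of its torus is an ensemble of $u_0$. The law of $u(t,\cdot)$ converges to $\E\mathsf m_{u_0}$ as $t\to\infty$.
\end{proposition}
\begin{proof}
Potentials with a multiple periodic eigenvalue lie in a countable union of zero sets of locally defined analytic discriminants. By (K2), none of these vanishes identically, so the union is null for the nondegenerate Gaussian law of $u_0$. The momentum and $\Delta(\mu)$ are constant on tori. Their flows are therefore translations of the tori, and $\mathsf m_{u_0}$ is an ensemble.

We claim that in every chart, $j\cdot\omega$ is nonconstant for each nonzero, finitely supported integer vector $j$. Near the zero potential, the resonant part of $\int|u|^4$ is proportional to $2(\sum I_n)^2-\sum I_n^2$. Hence $\partial_{I_n}(j\cdot\omega)$ at $I=0$ is a nonzero multiple of $2\sum_mj_m-j_n$; see also \cite{GK}. This cannot vanish for all $n$.

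Suppose that $j\cdot\omega$ equals a constant $\varpi$ in one chart. Then each torus of that chart with all $z_n\ne0$ carries a nonconstant continuous eigenfunction of frequency $\varpi$. Expanding it in the angles of an overlapping chart gives $j'\cdot\omega'=\varpi$ on that torus, for some $j'\ne0$. By Baire's theorem and analyticity, one such relation holds on the whole second chart.

It therefore suffices to join any chart to the chart at $0$ by a path of potentials with simple periodic eigenvalues. Start with a path given by (K3). A real periodic eigenvalue means that $M(\lambda)=\pm I$ for some real $\lambda$. For $u\ne0$, the map $u\mapsto M(\lambda)\in SU(2)$ is a submersion. Indeed, a vector annihilating its differential would give a nonzero solution of the second equation in \eqref{lax} that is parallel to $e_3$, forcing $Q=0$. The condition thus has codimension three in $(\lambda,u)$, and a generic perturbation of the path avoids it. This proves the claim.

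A nonconstant analytic function of a nondegenerate Gaussian vector has an absolutely continuous law. By the Riemann--Lebesgue lemma, $\E[f(u_0)e^{itj\cdot\omega(u_0)}]\to0$ for every bounded $f$ supported in a chart and every $j\ne0$. Cover a set of full measure by countably many charts, and approximate a bounded continuous observable on each torus by its Fej\'er means. Only the constant term survives as $t\to\infty$.
\end{proof}

\subsection{Lax spectrum of the initial data}

\begin{lemma}\label{lem:spec}
Every sequence $\ell\to\infty$ has a subsequence along which, almost surely, $\|u_0-1\|_{C^j}\to0$ for all $j$ and the following hold.
\begin{enumerate}
\item[(a)] For every $N$, all $\mu\in\Sigma$ satisfy $\im\mu\le C_N(1+(\re\mu)^2)^{-N}$. All limit points of $\Sigma$ lie in $\R\cup[-i,i]$.
\item[(b)] In a fixed neighborhood of any interior point of $[0,i]$, we have $\Delta=2\cos(\ell s)+o(e^{\ell|\im s|})$. The zeros of $\Delta^2-4$ there are simple and separated by at least $c\eps\ell^{-2}$. At distance $\eps\ell^{-4}$ from a zero, $|\Delta^2-4|\ge e^{-o(\ell)}$.
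\end{enumerate}
\end{lemma}
\begin{proof}
By Gaussian tail bounds and the Borel--Cantelli lemma, we may assume that $\|\xi\|_{C^j}=O(\log\ell)$ for each $j$.

(a) Let $\mu=\alpha+i\eta\in\Sigma$ with $\eta>0$, and let $\varphi$ be a solution of the linear system in \eqref{lax} with a Floquet multiplier of modulus one. For a real periodic vector field $V$, set $\mathcal E=\partial_xV-2(\alpha e_3+Q)\times V$. Then
\[
\partial_x(\varphi^*V\cdot\sigma\varphi)=\varphi^*\mathcal E\cdot\sigma\varphi+2\eta V^3|\varphi|^2 .
\]
Integrating over a period gives $2\eta\min V^3\le\max|\mathcal E|$. The choice $V=e_3$ yields $\eta\le\|u_0\|_\infty$. The choice $V=e_3-e_2/\alpha$ yields $\eta\le(1+1/|\alpha|)\|u_0-1\|_\infty$. For large $|\alpha|$, the choice $V=e_3+\sum_{k\le2N}\Lambda_k\alpha^{-k}$ yields $\eta\le C\alpha^{-2N}$.

(b) Put $\delta=\eps\ell\log\ell$. For the plane wave, the system has eigenvalues $\mp is$ and eigenvectors $(1,i(\mu\mp s))$. In this basis, Duhamel's formula gives $M=e^{-i\ell s\sigma_3}+O(\delta e^{\ell|\im s|})$, which is the first claim. It also confines the zeros to the discs $|\vartheta|\le1$, where $\vartheta=\ell s-\pi j$ and $j\in\Z$. On such a disc,
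\[
(-1)^jM=e^{-i\vartheta\sigma_3}\big(I+\eps J(\vartheta)+O(\delta^2)\big),
\]
where $J$ is analytic, linear in $(\xi,\bar\xi)$, and $\eps J=O(\delta)$.

Up to factors bounded above and below, the off-diagonal entries of $J(0)$ are $\int_0^\ell e^{\pm2isx}(\bar\xi-(\mu\pm s)^2\xi)\dd x$, evaluated at $s=\pi j/\ell$. These are circular Gaussian variables with variance at least $c\ell$. By a union bound over $j$ and the Borel--Cantelli lemma, we may assume that they all exceed $1/\ell$ in modulus.

Now $\Delta^2-4=w^2+g$, where $w=M_{11}-M_{22}=\mp2i\sin\vartheta+O(\delta)$ is a coordinate on the disc and $g=4M_{12}M_{21}=O(\delta^2)$. So the zeros lie in $|\vartheta|\le C\delta$. Since $\delta^2=o(\eps/\ell)$ by \eqref{noise}, in that region $g=g_0(1+o(1))$ for a constant $g_0$ with $|g_0|\ge c\eps^2\ell^{-2}$. By Rouch\'e's theorem there are exactly two zeros $\vartheta_1,\vartheta_2$, located at $w=\pm\sqrt{-g_0}\,(1+o(1))$. This gives the separation. The minimum principle gives $|\Delta^2-4|\ge c|\vartheta-\vartheta_1||\vartheta-\vartheta_2|$ on the disc, and the last claim follows from $\log(1/\eps)=o(\ell)$.
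\end{proof}

\end{document}
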